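\documentclass[11pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA*}{Theorem~A}
\newtheorem*{theoremB*}{Theorem~B}
\newtheorem*{theoremC*}{Theorem~C}
\newtheorem*{problem*}{Problem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{{\bf X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\Ell}{\mathcal{E}}
\newcommand{\Net}{\mathcal{N}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\Proj}{{\rm Proj}}
\newcommand{\conv}{{\rm conv}}
\newcommand{\tr}{{\rm tr}}
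\newcommand{\ap}{\mathsf{a}}
\newcommand{\step}[1]{\smallskip\noindent{\it #1.}}

\title{Property (H) and weak Hilbert spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Banach space has Pisier's property (H) if every
$\lambda$--unconditional sequence $x_1,\dots,x_k$ of norm one vectors in it satisfies
$$
K(\lambda)^{-1}\sqrt{k}\leq\Big\|\sum_{t=1}^k x_t\Big\|\leq K(\lambda)\sqrt{k},
$$
with $K(\lambda)$ independent of $k$.
All weak Hilbert spaces have this property, and the question whether
the converse holds goes back to 1988.
We answer it in the negative. Using random polytopes,
we construct a space of cotype $2$ which has property (H)
and fails the approximation property.
We also prove that half of the converse is true:
the lower estimate above is equivalent to weak cotype $2$.
Consequently, a space is weak Hilbert if and only if both the space and its dual have property (H),
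and property (H) is not self-dual.
Finally, $n$--dimensional subspaces of a space with property (H)
are within distance $O(\log^\beta n)$ of $\ell_2^n$ for some $\beta$,
and no single $\beta$ works for all such spaces.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Let $\X$ be a real Banach space, and let $\lambda\geq1$.
Non-zero vectors $x_1,\dots,x_k$ in $\X$ form a {\it $\lambda$--unconditional sequence} if
$\|\sum_t\sigma_ta_tx_t\|\leq\lambda\,\|\sum_ta_tx_t\|$
for all scalars $a_t$ and all signs $\sigma_t$.
The space has {\it property (H)} if for each $\lambda$ there is $K(\lambda)<\infty$ such that
\begin{equation}\label{eq:H}
K(\lambda)^{-1}\sqrt{k}\leq\Big\|\sum_{t=1}^k x_t\Big\|\leq K(\lambda)\sqrt{k}
\end{equation}
for every $k$ and every $\lambda$--unconditional sequence $x_1,\dots,x_k$ of norm one vectors.
(The property of Kasparov and Yu which carries the same name, see \cite{BGLMPS}, is a different notion.)

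Property (H) was introduced by Pisier \cite{Pisier88} together with the class of {\it weak Hilbert spaces}.
A space $\X$ belongs to that class if, for some $C<\infty$, each finite-dimensional $E\subset\X$
has a subspace of dimension at least $C^{-1}\dim E$ which is $C$--isomorphic to a Euclidean space
and $C$--complemented in $\X$.
The theory grew out of the work of Milman and Pisier \cite{MiP86} on weak cotype and weak type,
and is presented in \cite[Chapters~10--15]{Pisier89}.
Its basic non-Hilbertian example is the $2$--convexified Tsirelson space, studied by Johnson \cite{Johnson80}.

Pisier proved that weak Hilbert spaces have property (H), and also the {\it approximation property}:
the identity is a limit of finite rank operators, uniformly on compact sets.
By a theorem of Johnson (see \cite[Chapter~14]{Pisier89}), spaces with property (H) are reflexive and
{\it asymptotically Hilbertian}. The latter means that, for some $C$ and every $n$,
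there is a subspace of finite codimension all of whose $n$--dimensional subspaces are $C$--Euclidean.
Whether property (H) characterizes weak Hilbert spaces was left open in \cite{Pisier88}.
Nielsen and Tomczak-Jaegermann \cite{NT92} showed that it does among Banach lattices.
To our knowledge, the general question has remained unsolved.
Our first result settles it.

\begin{theoremA*}[Property (H) without the approximation property]
There is a separable Banach space of cotype $2$ which has property (H), with $K(\lambda)=C\lambda^2$,
and fails the approximation property. In particular, it is not a weak Hilbert space.
\end{theoremA*}

\begin{remark*}
The closest earlier example that we know is the asymptotically Hilbertian space without the approximation
property found by Casazza, Garc\'ia and Johnson \cite{CGJ01}.
In view of Johnson's theorem, Theorem~A strengthens their result.
\end{remark*}

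The weak Hilbert property is the conjunction of weak cotype $2$ and weak type $2$.
The first of these (see Definition~\ref{def:wc}) says that every finite-dimensional subspace has
uniformly Euclidean subspaces of proportional dimension \cite{MiP86},
and it yields the left inequality in \eqref{eq:H}. The second yields the right inequality.
Theorem~A shows that the second implication cannot be reversed.
The first one can, with no structural assumption on the space.

\begin{theoremB*}[Unconditional sequences determine weak cotype $2$]
A Banach space has weak cotype $2$ if and only if, for every $\lambda$,
its $\lambda$--unconditional sequences of norm one vectors satisfy the left inequality in \eqref{eq:H}
with some $K(\lambda)<\infty$. It is enough to assume this for $\lambda=3$.
\end{theoremB*}

Together, the two theorems give the exact relation between the two notions.

\begin{corollary*}[Duality]
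A Banach space $\X$ is a weak Hilbert space if and only if both $\X$ and $\X^*$ have property (H).
There is a space with property (H) whose dual fails it.
\end{corollary*}

\subsection{Euclidean distances in spaces with property (H)}
Write $d_{BM}$ for the Banach--Mazur distance, and put
$$
d_n(\X):=\sup\big\{d_{BM}(E,\ell_2^{\dim E}):\;E\subset\X,\;1\leq\dim E\leq n\big\}.
$$
Weak Hilbert spaces satisfy $d_n(\X)=O(\log n)$ \cite{Pisier88}.
For spaces with property (H), the theorems of Maurey--Pisier \cite{MP76} and Kwapie\'n \cite{Kwapien}
give $d_n(\X)\leq n^{o(1)}$.
Since the two classes differ, one may ask how fast $d_n$ can grow in the larger one.
The answer is: like an arbitrary power of the logarithm, and no faster.

\begin{theoremC*}[Growth of Euclidean distances]\hfill
\begin{itemize}
\item[(a)] If $\X$ has property (H), then there are $C,\beta<\infty$ such that
$d_n(\X)\leq C\log^\beta n$ for all $n\geq2$.
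\item[(b)] For every $\beta<\infty$, the space in Theorem~A can be chosen so that
$d_n(\X)\geq c\log^\beta n$ for some $c>0$ and all $n\geq 2$.
\end{itemize}
\end{theoremC*}

\subsection{Outline of the argument}
The construction starts from the work of Huang and Tikhomirov \cite{HT26},
who proved a dimension-free cotype bound for Gaussian polytopes.
They treat a given sequence of vectors by comparing its random sign combinations with sparse combinations of vertices.
Two of their ideas are used here.
The first is to play sparse representations against the fact that vectors in the kernel of a Gaussian matrix
are {\it incompressible}, that is, far from sparse \cite[Lemma~3.4]{HT26}; this fact originates with Kashin \cite{Kashin}.
The second is to replace the sign-dependent supports of those representations by one set $J$,
made of the vertices that correlate strongly with the random sum \cite[Section~3.2]{HT26}.
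In \cite{HT26}, these ideas exclude copies of $\ell_\infty^k$.
We use them to exclude all unconditional sequences that violate \eqref{eq:H}.
The versions we need are proved below.

\subsubsection{One scale}
Let $v_i$ be almost orthogonal unit vectors, and consider the convex hull of the points $\pm\sqrt{s}\,v_i$
and the Euclidean ball.
Its norm is much smaller than the Euclidean norm on combinations of far fewer than $s$ of the $v_i$,
and is comparable to it on generic vectors.
Adding up such norms over many values of $s$, we obtain spaces far from weak Hilbert.
However, the $v_i$ then contain long unconditional sequences, and these violate \eqref{eq:H}.

To remove such sequences, we replace the ball by the ellipsoid $\{\|x\|_2^2+\|Gx\|_2^2\leq1\}$,
where $G$ is a Gaussian matrix with about $s^3$ rows.
A bounded operator of small rank almost annihilates most terms of a long unconditional sequence.
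Those terms are therefore incompressible, and on them the norm at scale $s$ is Hilbertian.
On the other hand, a sequence of length less than $\sqrt s$ is controlled at scale $s$ by its norms at the scales $s$ and $\sqrt{s}$.
If each scale is the square of the preceding one, then for a given length only three scales escape both arguments.
This gives the right inequality in \eqref{eq:H} (Proposition~\ref{prop:upper}).
The left one follows from a cotype $2$ estimate (Proposition~\ref{prop:cotype}).

\subsubsection{Failure of the approximation property}
We take the vertices from random orthonormal bases of the spaces $Z_m\oplus Z_{m+1}$, where $\dim Z_m=2^m$.
The difference of the normalized traces on $Z_{m+1}$ and $Z_m$ is represented by an operator
which moves each of these basis vectors to a vector almost orthogonal to all vertices.
Hence that difference has small nuclear norm, and the trace argument of Enflo \cite{Enflo} and Davie \cite{Davie} applies.
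The use of random polytopes in basis and approximation problems is due to Gluskin \cite{Gluskin} and Szarek \cite{Szarek}.

\subsubsection{Proofs of Theorems~B and~C}
Here we have to find unconditional sequences.
Suppose that $n$ vectors of norm at least $1/2$ satisfy an upper $\ell_2$--estimate.
A random choice of $\sqrt{\log n}$ of them is unconditional, by a finite form of the
familiar argument for spreading models of weakly null sequences (cf.\ \cite{BS74}).
Further, $k$ random signed blocks are unconditional once their length exceeds a power of $\log k$.
This step follows the concentration method of Amir and Milman \cite{AM80} and Gowers \cite{Gowers}.
One application of the first fact and two of the second cover all lengths from $1$ to $n$,
so \eqref{eq:H} is invoked a bounded number of times. This proves Theorem~B.
For Theorem~C(a) the upper $\ell_2$--estimate is not available.
We can then pass only from $n^{19/20}$ to $n$, and $O(\log\log n)$ steps are needed.

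\subsection{Open problems}
Our results leave the following questions unanswered.

\begin{problem*}[Weak Hilbert subspaces]
Does every infinite-dimensional space with property (H) contain an infinite-dimensional weak Hilbert space?
\end{problem*}

\begin{problem*}[Beyond lattices]
Must a space with property (H) and the Gordon--Lewis property be a weak Hilbert space?
\end{problem*}

\section{Preliminaries}

\subsection{Notation and definitions}
All spaces are real, and $[k]:=\{1,\dots,k\}$.
The symbols $\sigma_t$ denote independent uniform signs, and $g_i$ independent standard Gaussian variables.
Euclidean norms are written $\|\cdot\|_2$, and $\Proj_F$ is the orthogonal projection onto $F$.
Positive constants $c,C$ may change from line to line; their dependence on parameters is stated where they are used.
We use Khintchine's inequalities in the form
$$
\|a\|_2\leq\sqrt2\;\Exp\Big|\sum_t\sigma_ta_t\Big|,\qquad
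\Exp\Big|\sum_t\sigma_ta_t\Big|^4\leq3\|a\|_2^4 .
$$

\begin{definition}[Cotype]
A space has {\it cotype $q$ with constant $C$} if
$(\sum_t\|x_t\|^q)^{1/q}\leq C\,(\Exp\|\sum_t\sigma_tx_t\|^2)^{1/2}$ for all finite sequences $(x_t)$ in it.
\end{definition}

By Kahane's inequality, the second moment may be replaced by the first at the cost of a universal factor.
The same is true of Gaussian sums.

\begin{definition}[Weak cotype $2$ \cite{MiP86}]\label{def:wc}
For an operator $u:\ell_2^N\to\X$ and $k\in[N]$, let
$$
\ell(u):=\Exp\,\Big\|\sum_{i=1}^Ng_i\,ue_i\Big\|,\qquad
\ap_k(u):=\min\big\{\|u|_F\|:\;F\subset\ell_2^N,\;{\rm codim}\,F<k\big\}.
$$
The space $\X$ has {\it weak cotype $2$} if there is $C$ such that
$\sqrt{k}\,\ap_k(u)\leq C\,\ell(u)$ for all $N$, $u$ and $k$.
\end{definition}

\begin{definition}[Subgaussian variables]
A random variable $\xi$ is {\it $L$--subgaussian} if $\Exp\exp(\xi^2/L^2)\leq2$.
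\end{definition}

\subsection{Known results}
We rely on the following statements.

\begin{theorem}[Pisier \cite{Pisier82,Pisier88}; see {\cite[Chapters~11, 12, 14, 15]{Pisier89}}]\label{th:pisier}
A weak Hilbert space has property (H) and the approximation property, and its dual is a weak Hilbert space.
If $\X$ does not contain the spaces $\ell_1^k$ uniformly, and both $\X$ and $\X^*$ have weak cotype $2$,
then $\X$ is a weak Hilbert space.
\end{theorem}

\begin{theorem}[Maurey--Pisier \cite{MP76}]\label{th:MP}
Let $\X$ be infinite-dimensional, and let $q\in[2,\infty]$ be the infimum of its cotypes.
Then $\X$ contains $2$--isomorphic copies of $\ell_q^k$ for all $k$.
If $q<\infty$, then $\Exp\|\sum_tg_tx_t\|\leq C\,\Exp\|\sum_t\sigma_tx_t\|$ for all finite sequences in $\X$, with $C=C(\X)$.
\end{theorem}

\begin{theorem}[Kwapie\'n \cite{Kwapien}; see also \cite{TJ89}]\label{th:kwapien}
If all finite sequences in an $n$--dimensional space $E$ satisfy
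$L_1^{-1}(\sum_i\|x_i\|^2)^{1/2}\leq\Exp\|\sum_ig_ix_i\|\leq L_2(\sum_i\|x_i\|^2)^{1/2}$,
then $d_{BM}(E,\ell_2^n)\leq CL_1L_2$, with $C$ universal.
\end{theorem}

\begin{theorem}[Concentration; see {\cite[Chapter~5]{Ver18}}]\label{th:conc}
Let $f:\ell_2^d\to\R$ be $1$--Lipschitz, and let $\xi$ be a random vector in $\R^d$.
For a universal constant $C$, the variable $f(\xi)-\Exp f(\xi)$ is
\begin{itemize}
\item[(a)] $C$--subgaussian if $\xi$ is standard Gaussian;
\item[(b)] $C/\sqrt d$--subgaussian if $\xi$ is uniform on the unit sphere;
\item[(c)] $C$--subgaussian if $f$ is convex and $\xi$ has independent coordinates in $[-1,1]$
{\rm(}Talagrand \cite{Talagrand}{\rm)}.
\end{itemize}
\end{theorem}

\subsection{Global objects}
The objects below remain fixed throughout the proof of Theorem~A.
Let $j_0\geq4$ be a large universal integer, and let $m_0:=2^{j_0+2}$.

\begin{itemize}
\item {\bf Blocks $Z_m$.} For $m\geq m_0$, let $Z_m$ be a Euclidean space of dimension $2^m$.
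Let $\Hil$ be the algebraic orthogonal sum of these spaces, and write $\Proj_m:=\Proj_{Z_m}$.

\item {\bf Scales $s_j$.} We put $s_j:=2^{2^j}$, so that $s_{j+1}=s_j^2$.

\item {\bf Windows $E_j$.} For $j\geq j_0$, let $E_j$ be the sum of the blocks $Z_m$ with $2^{j+2}\leq m\leq s_j$.
Put $Q_j:=\Proj_{E_j}$, $Q_{j_0-1}:=0$, and $\Delta_j:=Q_j(\Id-Q_{j-1})$.

\item {\bf Bases $\Y_m$ and matrices $G_j$.} These are supplied by Lemmas~\ref{lem:bases} and~\ref{lem:G}.
\end{itemize}

For $j\geq j_0$ we have $2^{j+3}\leq s_j$, so consecutive windows overlap.
Thus $\Delta_{j_0}=Q_{j_0}$, while for $j>j_0$ the operator $\Delta_j$ projects onto the blocks with $s_{j-1}<m\leq s_j$.
In particular,
\begin{equation}\label{eq:proj}
\sum_{j\geq j_0}\Delta_j=\Id,\qquad
\|Q_jx\|_2^2\leq\|Q_{j-1}x\|_2^2+\|\Delta_jx\|_2^2 .
\end{equation}
We also note that
\begin{equation}\label{eq:small}
2\cdot2^{-m/3}\leq 2s_j^{-4/3}\leq 1/s_j\qquad\mbox{whenever }j\geq j_0\mbox{ and }m\geq2^{j+2}.
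\end{equation}

\subsection{Random bases and Gaussian matrices}

\begin{lemma}[Random bases]\label{lem:bases}
If $j_0$ is large enough, there are orthonormal bases $\Y_m$ of $Z_m\oplus Z_{m+1}$, $m\geq m_0$,
whose disjoint union $\Y$ satisfies
$$
\big|\langle\Proj_my,y'\rangle-\mu_m(y,y')\big|\leq2^{-m/3}
\qquad\mbox{for all }m\geq m_0\mbox{ and }y,y'\in\Y.
$$
Here $\mu_m(y,y')$ equals $1/3$ if $y=y'\in\Y_m$, equals $2/3$ if $y=y'\in\Y_{m-1}$, and is zero otherwise.
\end{lemma}
\begin{proof}
Choose the bases independently according to Haar measure, and set $\Y_{m_0-1}:=\emptyset$.
For a given $m$, the left side vanishes unless $y,y'\in\Y_{m-1}\cup\Y_m$, which leaves at most $25\cdot4^m$ pairs.
If $y=y'$, then $\|\Proj_my\|_2^2$ has mean $\mu_m(y,y)$, and it is a $2$--Lipschitz function
on the unit sphere of a space of dimension at least $2^m$.
If $y\neq y'$, condition on $y$. Then $y'$ is uniform on the unit sphere of a subspace of dimension at least $2^m$,
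and $\langle\Proj_my,y'\rangle$ is a $1$--Lipschitz linear function of $y'$.
By Theorem~\ref{th:conc}(b), the total probability of failure is at most
$\sum_{m\geq m_0}50\cdot4^m\exp(-c\,2^{m/3})$, which is less than one for large $m_0$.
\end{proof}

The next statement is the Johnson--Lindenstrauss lemma \cite{JL84} with our parameters.

\begin{lemma}[Gaussian matrices]\label{lem:G}
For every $j\geq j_0$ there are an integer $D_j\leq Cs_j^3$, with $C$ universal, and a linear map $G_j:E_j\to\R^{D_j}$ such that
$$
\big|\langle G_jQ_jy,G_jQ_jy'\rangle-\langle Q_jy,Q_jy'\rangle\big|\leq1/s_j
\qquad\mbox{for all }y,y'\in\Y.
$$
\end{lemma}
\begin{proof}
At most $6\cdot2^{s_j}$ of the vectors $Q_jy$ are non-zero, and all have length at most one.
Let $G_j$ have independent $N(0,1/D_j)$ entries.
By Bernstein's inequality \cite[Section~2.8]{Ver18}, a given pair fails with probability at most $2\exp(-cD_j/s_j^2)$.
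A union bound finishes the proof.
\end{proof}

\subsection{A sufficient condition for unconditionality}
The following lemma will be used for Theorems~B and~C.

\begin{lemma}\label{lem:net}
Let $\Phi$ be a norm on $\R^k$ which is invariant under changes of signs of the coordinates.
Let $z_1,\dots,z_k\in\X$, and put $F(a):=\|\sum_ta_tz_t\|$.
Assume that for each $a\in\R^k$ there is $a'$ with
$$
\Phi(a')\leq\Phi(a),\qquad\Phi(a-a')\leq\tfrac1{10}\Phi(a),\qquad|F(a')-\Phi(a')|\leq\tfrac1{10}\Phi(a').
$$
\begin{itemize}
\item[(a)] If $\X$ satisfies the left inequality in \eqref{eq:H} for $\lambda=3$ with constant $K$, then
$\Phi(1,\dots,1)\geq(2K)^{-1}\sqrt k\,\min_t\Phi(e_t)$.
\item[(b)] If $\X$ satisfies the right inequality in \eqref{eq:H} for $\lambda=3$ with constant $K$, then
$\Phi(1,\dots,1)\leq2K\sqrt k\,\max_t\Phi(e_t)$.
\end{itemize}
\end{lemma}
\begin{proof}
The number $\Lambda:=\max_{a\neq0}F(a)/\Phi(a)$ satisfies $\Lambda\leq\frac{11}{10}+\frac{\Lambda}{10}$, so $\Lambda\leq\frac{11}9$.
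Then $F(a)\geq F(a')-F(a-a')\geq(\frac{81}{100}-\frac{11}{90})\Phi(a)$.
Thus $\frac23\Phi\leq F\leq\frac43\Phi$, and $(z_t)$ is $2$--unconditional.
Hence the assumed inequality applies to $F(a)$ with $a_t:=1/\|z_t\|$.
These coefficients lie between $\frac34(\max_t\Phi(e_t))^{-1}$ and $\frac32(\min_t\Phi(e_t))^{-1}$.
Since $\Phi$ is monotone in the absolute values of the coordinates,
$$
\frac{\Phi(1,\dots,1)}{2\max_t\Phi(e_t)}\leq F(a)\leq\frac{2\,\Phi(1,\dots,1)}{\min_t\Phi(e_t)},
$$
and both assertions follow.
\end{proof}

\section{The space of Theorem~A}

We first study a single scale, with universal constants.
We then combine the scales, verify property (H), and disprove the approximation property.

\begin{definition}[Admissible systems]\label{def:adm}
Let $s\geq1$ be an integer, let $(v_i)_{i\in I}$ be a finite family in a Euclidean space $E$,
and let $G:E\to\R^D$ be linear. The system is {\it $s$--admissible} if
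\begin{itemize}
\item[(i)] $\frac12\leq\|v_i\|_2\leq1$ for all $i$, and $|\langle v_i,v_{i'}\rangle|\leq1/s$ for $i\neq i'$;
\item[(ii)] $\sum_i\langle x,v_i\rangle^2\leq2\|x\|_2^2$ for all $x\in E$;
\item[(iii)] $|\langle Gv_i,Gv_{i'}\rangle-\langle v_i,v_{i'}\rangle|\leq1/s$ for all $i,i'$.
\end{itemize}
For such a system we write $Aa:=\sum_ia_iv_i$, and define two norms on $E$:
$$
\|x\|_{\Ell}:=\big(\|x\|_2^2+\|Gx\|_2^2\big)^{1/2},\qquad
\|x\|_B:=\min_{a\in\R^I}\Big(\frac{\|a\|_1}{\sqrt s}+\|x-Aa\|_{\Ell}\Big).
$$
A decomposition $x=Aa+r$ attaining the minimum is called {\it optimal}.
\end{definition}

The unit ball $B$ is the convex hull of the polytope $\conv\{\pm\sqrt s\,v_i\}$ and the ellipsoid $\Ell$.

\subsection{Incompressibility and cotype}
Fix an $s$--admissible system.
The next lemma shows that a vector close to $\ker G$ cannot be represented more cheaply by using the vertices.

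\begin{lemma}[The kernel of $G$ is incompressible]\label{lem:incomp}
For every $x\in E$,
\begin{equation}\label{eq:incomp}
\big|\|Gx\|_2-\|x\|_2\big|\leq2\|x\|_B,
\end{equation}
and consequently
\begin{equation}\label{eq:sandwich}
\|x\|_B\leq\|x\|_{\Ell}\leq2\|x\|_2+2\|x\|_B.
\end{equation}
\end{lemma}
\begin{proof}
Let $x=Aa+r$ be optimal. By (iii), $\big|\|GAa\|_2^2-\|Aa\|_2^2\big|\leq\|a\|_1^2/s$, and hence
$\big|\|GAa\|_2-\|Aa\|_2\big|\leq\|a\|_1/\sqrt s$.
Replacing $Aa$ by $x$ changes the left side by at most $\|r\|_2+\|Gr\|_2\leq2\|r\|_\Ell$.
This proves \eqref{eq:incomp}.
For \eqref{eq:sandwich}, take $a=0$ in the definition of $\|x\|_B$, and use $\|x\|_\Ell\leq\|x\|_2+\|Gx\|_2$.
\end{proof}

\begin{proposition}\label{prop:cotype}
The space $(E,\|\cdot\|_B)$ has cotype $2$ with a universal constant.
\end{proposition}
\begin{proof}
Given $x_1,\dots,x_k\in E$, put
$$
S:=\sum_{t=1}^k\sigma_tx_t,\qquad\kappa:=\big(\Exp\|S\|_B^2\big)^{1/2},\qquad
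w_i:=\big(\Exp\langle S,v_i\rangle^2\big)^{1/2}=\Big(\sum_{t=1}^k\langle x_t,v_i\rangle^2\Big)^{1/2}.
$$
Let $J\subset I$ consist of $s$ indices with the largest $w_i$, or let $J:=I$ if $|I|<s$.

\step{The set $J$}
By (i), $\sum_{i\in J}|\langle v_{i'},v_i\rangle|\leq2$ for each $i'\in I$.
Applying this and (ii) to an optimal decomposition $x=Aa+r$, we get
\begin{equation}\label{eq:J1}
\sum_{i\in J}|\langle x,v_i\rangle|\leq2\|a\|_1+\sqrt{2s}\,\|r\|_2\leq2\sqrt s\,\|x\|_B,\qquad x\in E.
\end{equation}
Take $x=S$ and average. Khintchine's inequality and the choice of $J$ give
\begin{equation}\label{eq:J2}
\sum_{i\in J}w_i\leq3\sqrt s\,\kappa,\qquad w_i\leq3\kappa/\sqrt s\quad\mbox{for }i\notin J.
\end{equation}
Define a linear operator $U$ by $Ux:=\sum_{i\in J}\|v_i\|_2^{-2}\langle x,v_i\rangle v_i$.
By \eqref{eq:J1},
$$
\|Ux\|_B\leq\frac4{\sqrt s}\sum_{i\in J}|\langle x,v_i\rangle|\leq8\|x\|_B.
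$$
The first of these inequalities, the triangle inequality in $\ell_2^k$, and \eqref{eq:J2} yield
\begin{equation}\label{eq:Upart}
\Big(\sum_t\|Ux_t\|_B^2\Big)^{1/2}\leq\frac4{\sqrt s}\sum_{i\in J}w_i\leq12\kappa.
\end{equation}

\step{The Euclidean norm of the remainder}
Put $R:=S-US$ and $\rho:=(\Exp\|R\|_2^2)^{1/2}$. We have $\|R\|_B\leq9\|S\|_B$, and we claim that $\rho\leq C\kappa$.
By (i), for every $i\in I$,
$$
|\langle R,v_i\rangle|\leq{\bf 1}_{\{i\notin J\}}\,|\langle S,v_i\rangle|+\frac4s\sum_{i'\in J}|\langle S,v_{i'}\rangle|,
$$
so $\Exp\langle R,v_i\rangle^2\leq225\kappa^2/s$ by \eqref{eq:J2}.
As $R$ is linear in $\sigma$, Khintchine's inequality and (ii) give
\begin{equation}\label{eq:four}
\Exp\|A^\top R\|_4^4\leq3\sum_{i\in I}\big(\Exp\langle R,v_i\rangle^2\big)^2\leq C\kappa^2\rho^2/s.
\end{equation}
For each $\sigma$, let $R=Aa+r$ be an optimal decomposition.
Condition (i) implies $\frac14\|a\|_2^2\leq\|Aa\|_2^2+\|a\|_1^2/s$. Therefore
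$$
\|a\|_1\leq\sqrt s\,\|R\|_B,\qquad\|a\|_2\leq2\big(\|R\|_2+\|R\|_B\big).
$$
Since $\|a\|_{4/3}\leq\|a\|_1^{1/2}\|a\|_2^{1/2}$, we have
$$
\|R\|_2^2=\langle A^\top R,a\rangle+\langle R,r\rangle
\leq\|A^\top R\|_4\,\|a\|_1^{1/2}\,\|a\|_2^{1/2}+\|R\|_2\,\|R\|_B.
$$
Take expectations, and apply H\"older's inequality and \eqref{eq:four}:
$$
\rho^2\leq C\Big(\frac{\kappa^2\rho^2}{s}\Big)^{1/4}(s\kappa^2)^{1/4}(\rho+\kappa)^{1/2}+9\rho\kappa\leq C'\kappa(\rho+\kappa).
$$
The claim follows.

\step{Conclusion}
The norm $\|\cdot\|_\Ell$ is Hilbertian, so \eqref{eq:sandwich} gives
$$
\sum_t\|x_t-Ux_t\|_B^2\leq\sum_t\|x_t-Ux_t\|_\Ell^2=\Exp\|R\|_\Ell^2\leq8\rho^2+8\,\Exp\|R\|_B^2\leq C\kappa^2.
$$
Together with \eqref{eq:Upart}, this shows that $\sum_t\|x_t\|_B^2\leq C\kappa^2$.
\end{proof}

\subsection{Definition of the space}
For $j\geq j_0$, let the {\it generators of level $j$} be the non-zero vectors among
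$$
Q_jy,\qquad y\in\Y_m,\quad m_0\leq m<s_j.
$$
Together with $G_j$, they form an $s_j$--admissible system in $E_j$.
Indeed, a generator either equals $y$, or equals $\Proj_{m+1}y$ with $m+1=2^{j+2}$.
In both cases its length is in $[\frac12,1]$, by Lemma~\ref{lem:bases}.
For $y\neq y'$, the product $\langle Q_jy,Q_jy'\rangle$ is a sum of at most two non-zero terms
$\langle\Proj_my,y'\rangle$ with $m\geq2^{j+2}$, so (i) follows from Lemma~\ref{lem:bases} and \eqref{eq:small}.
Condition (ii) holds because each block meets the spans of at most two of the bases.
Condition (iii) follows from Lemma~\ref{lem:G}.

Let $\|\cdot\|_{B_j}$ and $\|\cdot\|_{\Ell_j}$ be the associated norms on $E_j$, and put
$$
N_j(x):=\|Q_jx\|_{B_j},\qquad h_j(x):=\|Q_jx\|_{\Ell_j},\qquad x\in\Hil.
$$
By the choice of the generators,
\begin{equation}\label{eq:vertex}
N_j(y)\leq s_j^{-1/2}\qquad\mbox{for }y\in\Y_m,\;\;m<s_j.
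\end{equation}

\begin{definition}[The space $\X$]
Fix $\beta\geq2$, and let $\theta:=2^{\beta+1}$. Let $\X$ be the completion of $\Hil$ in the norm
\begin{equation}\label{eq:norm}
\|x\|:=\bigg(\sum_{j\geq j_0}\theta^{2j}\Big(\|\Delta_jx\|_2^2+N_j(x)^2\Big)\bigg)^{1/2}.
\end{equation}
\end{definition}

For the rest of this section, constants may depend on $\beta$ only.
The sum in \eqref{eq:norm} has finitely many non-zero terms for $x\in\Hil$, and $\|x\|_2\leq\|x\|$.
Hence the operators $\Proj_m,Q_j,\Delta_j$, and the functionals $\langle\cdot,f\rangle$ with $f\in\Hil$, extend continuously to $\X$.
The map $x\mapsto(\theta^j\Delta_jx,\theta^jQ_jx)_j$ identifies $\X$ with a closed subspace of an $\ell_2$--sum
of Euclidean spaces and of the spaces $(E_j,\|\cdot\|_{B_j})$.
So \eqref{eq:norm} is valid on all of $\X$, and Proposition~\ref{prop:cotype} shows that {\it $\X$ has cotype $2$}.

\subsection{Sign combinations in $\X$}
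We need the following comparison of consecutive levels.

\begin{lemma}\label{lem:transfer}
Let $j>j_0$. For every $x\in\X$ there is $z\in\Hil$ such that
$$
N_j(z)\leq s_{j-1}^{-1/2}N_{j-1}(x),\qquad
h_j(x-z)\leq4N_{j-1}(x)+2N_j(x)+2\|\Delta_jx\|_2.
$$
\end{lemma}
\begin{proof}
An optimal decomposition of $Q_{j-1}x$ at level $j-1$ provides a combination $z=\sum_ya_yy$
of vectors $y\in\Y_m$, $m<s_{j-1}$, for which
$$
\|a\|_1\leq\sqrt{s_{j-1}}\,N_{j-1}(x),\qquad\|Q_{j-1}(x-z)\|_2\leq N_{j-1}(x).
$$
The first assertion follows from \eqref{eq:vertex}, because $\sqrt{s_j}=s_{j-1}$.
Further, $\Delta_jz=0$, so \eqref{eq:proj} gives $\|Q_j(x-z)\|_2\leq N_{j-1}(x)+\|\Delta_jx\|_2$.
It remains to note that, by \eqref{eq:sandwich},
$h_j(x-z)\leq2\|Q_j(x-z)\|_2+2N_j(x)+2N_j(z)$.
\end{proof}

The next proposition is the main step.
It says that the average of $\|\sum_t\sigma_tx_t\|$ can be much larger than $\sqrt k$
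only if the maximum over signs is much larger than the average.

\begin{proposition}\label{prop:upper}
Let $x_1,\dots,x_k$ belong to the unit ball of $\X$, and let $M:=\max_\sigma\|\sum_t\sigma_tx_t\|$. Then
$$
\Exp\,\Big\|\sum_{t=1}^k\sigma_tx_t\Big\|^2\leq C\big(k+\sqrt k\,M\big).
$$
\end{proposition}
\begin{proof}
Put $S:=\sum_t\sigma_tx_t$.
By the parallelogram law, $\sum_j\theta^{2j}\,\Exp\|\Delta_jS\|_2^2\leq k$.
Thus we have to bound $\sum_j\theta^{2j}\,\Exp N_j(S)^2$.
Let $j_*$ be the largest $j\geq j_0$ with $s_j^4\leq k$, and let $j_*:=j_0-1$ if there is no such $j$.

\step{Levels $j\leq j_*+3$}
By \eqref{eq:incomp}, $\|G_jQ_jx\|_2\leq3\|x\|$ for all $x\in\X$ and all $j$.
If $\eta$ is a uniform vector of signs in $\R^{D_j}$, then
$$
\sum_t\|G_jQ_jx_t\|_2\leq\sqrt2\;\Exp_\eta\sum_t|\langle G_jQ_jx_t,\eta\rangle|
\leq\sqrt{2D_j}\,\max_\sigma\|G_jQ_jS\|_2\leq3\sqrt{2D_j}\,M.
$$
Each term on the left is at most $3$. Since $s_j^2\leq\sqrt k$ for $j_0\leq j\leq j_*$, it follows that
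$$
\sum_{j=j_0}^{j_*}\theta^{2j}\sum_t\|G_jQ_jx_t\|_2^2\leq CM\sum_{j=j_0}^{j_*}\theta^{2j}s_j^{3/2}
\leq C\sqrt k\,M\sum_{j\geq j_0}\theta^{2j}s_j^{-1/2}\leq C'\sqrt k\,M.
$$
Now we use incompressibility. By \eqref{eq:incomp},
$\|Q_jx_t\|_2\leq\|G_jQ_jx_t\|_2+2N_j(x_t)$.
Hence the numbers $\Sigma_j:=\theta^{2j}\sum_t\|Q_jx_t\|_2^2$ satisfy
$$
\sum_{j=j_0}^{j_*}\Sigma_j\leq C\big(k+\sqrt k\,M\big).
$$
By \eqref{eq:proj}, $\Sigma_j\leq\theta^2\Sigma_{j-1}+k$ for all $j\geq j_0$, where $\Sigma_{j_0-1}=0$.
So the last bound remains true, with a larger constant, when the sum runs up to $j_*+3$.
Finally, \eqref{eq:sandwich} gives
$$
\Exp N_j(S)^2\leq\Exp\,h_j(S)^2=\sum_th_j(x_t)^2\leq8\sum_t\big(\|Q_jx_t\|_2^2+N_j(x_t)^2\big),
$$
and therefore
$$
\sum_{j=j_0}^{j_*+3}\theta^{2j}\,\Exp N_j(S)^2\leq C\big(k+\sqrt k\,M\big).
$$

\step{Levels $j\geq j_*+4$}
For these levels, $j>j_0$ and $s_{j-1}\geq s_{j_*+3}=s_{j_*+1}^4>k$.
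Let $z_t$ be the vector given by Lemma~\ref{lem:transfer} for $x_t$. Then
$$
N_j(S)\leq\sum_tN_j(z_t)+h_j\Big(\sum_t\sigma_t(x_t-z_t)\Big).
$$
Apply the Cauchy--Schwarz inequality to the first term and the parallelogram law to the second:
\begin{align*}
\Exp N_j(S)^2&\leq\frac{2k}{s_{j-1}}\sum_tN_{j-1}(x_t)^2+2\sum_th_j(x_t-z_t)^2\\
&\leq C\sum_t\big(N_{j-1}(x_t)^2+N_j(x_t)^2+\|\Delta_jx_t\|_2^2\big).
\end{align*}
After multiplication by $\theta^{2j}$ and summation over $j$, the right side is at most $C\theta^2\sum_t\|x_t\|^2\leq C\theta^2k$.
This completes the proof.
\end{proof}

\subsection{Traces on consecutive blocks}
For $m\geq m_0$, consider the self-adjoint operator
$$
R_m:=\tfrac12\Proj_{m+1}-\Proj_m .
$$

\begin{lemma}\label{lem:pairs}
For every $m\geq m_0$ there is $\alpha_m>0$ such that for all $y\in\Y_m$ and $x\in\X$,
$$
|\langle x,R_my\rangle|\leq\alpha_m\|x\|,\qquad
\alpha_m\|y\|\leq C\Big(\frac{\log m}{m}\Big)^{\beta+1}.
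$$
\end{lemma}
\begin{proof}
Let $l\geq j_0$ be the largest integer with $2^{l+2}\leq m$, and put $\alpha_m:=\theta^{-l}$.
Then $\alpha_m\leq(8/m)^{\beta+1}$.
As $m+1\leq2^{l+3}\leq s_l$, the vector $f:=R_my$ lies in $E_l$, and $\|f\|_2\leq1$.
For every $y'\in\Y$, including $y'=y$, we have $\frac12\mu_{m+1}(y,y')=\mu_m(y,y')$.
So Lemma~\ref{lem:bases} and \eqref{eq:small} give
$$
|\langle Q_ly',f\rangle|=|\langle y',f\rangle|\leq2\cdot2^{-m/3}\leq1/s_l.
$$
If $Q_lx=Aa+r$ is an optimal decomposition at level $l$, then
$$
|\langle x,f\rangle|=|\langle Q_lx,f\rangle|\leq\|a\|_1/s_l+\|r\|_2\leq N_l(x)\leq\alpha_m\|x\|.
$$

To estimate $\|y\|$, let $p\geq j_0$ be the least integer with $s_p>m$.
Either $p=j_0$ or $s_{p-1}\leq m$, so $2^p\leq C\log m$.
We have $\Delta_jy=0$ for $j>p$.
For $j\geq p$ we have $N_j(y)^2\leq1/s_j$ by \eqref{eq:vertex}, and for $j<p$ we have
$N_j(y)^2\leq h_j(y)^2\leq3$ by Lemma~\ref{lem:G}. Hence
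$$
\|y\|^2\leq\theta^{2p}+3\sum_{j_0\leq j<p}\theta^{2j}+\sum_{j\geq p}\theta^{2j}/s_j\leq C\theta^{2p}\leq C'(\log m)^{2(\beta+1)},
$$
and the second assertion follows.
\end{proof}

\subsection{Theorems~A and~C(b)}

\begin{proof}[Proof of Theorem~A]
The space $\X$ is separable and has cotype $2$.

\step{Property (H)}
Let $x_1,\dots,x_k$ be a $\lambda$--unconditional sequence of norm one vectors.
Put $\rho:=(\Exp\|\sum_t\sigma_tx_t\|^2)^{1/2}$, and let $M$ be as in Proposition~\ref{prop:upper}.
Unconditionality gives $M\leq\lambda\rho$.
Thus $\rho^2\leq C(k+\lambda\sqrt k\,\rho)$, and so $\rho\leq C\lambda\sqrt k$.
Cotype $2$ gives $\rho\geq c\sqrt k$.
Since $\rho/\lambda\leq\|\sum_tx_t\|\leq\lambda\rho$, we obtain \eqref{eq:H} with $K(\lambda)=C\lambda^2$.

\step{The approximation property}
For a bounded operator $T$ on $\X$, let $\tr_m(T):=2^{-m}\,\tr(\Proj_mT|_{Z_m})$.
Computing the trace of $R_mT|_{Z_m\oplus Z_{m+1}}$ in the basis $\Y_m$, we find
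$$
\tr_{m+1}(T)-\tr_m(T)=2^{-m}\sum_{y\in\Y_m}\langle Ty,R_my\rangle.
$$
Since $\beta\geq2$, Lemma~\ref{lem:pairs} shows that the set
$$
\mathcal K:=\{0\}\cup\big\{m^2\alpha_m\,y:\;m\geq m_0,\;y\in\Y_m\big\}
$$
consists of a null sequence and its limit, so it is compact.
Write $\|T\|_{\mathcal K}:=\max_{z\in\mathcal K}\|Tz\|$.
As $|\Y_m|=3\cdot2^m$, the same lemma gives
$$
|\tr_{m+1}(T)-\tr_m(T)|\leq3m^{-2}\,\|T\|_{\mathcal K}.
$$
Also $|\tr_{m_0}(T)|\leq C\|T\|_{\mathcal K}$, because the span of $\mathcal K$ contains $Z_{m_0}$.
Hence $\tr_\infty(T):=\lim_m\tr_m(T)$ exists, is linear in $T$, and satisfies $|\tr_\infty(T)|\leq C\|T\|_{\mathcal K}$.

If $T$ has finite rank and range in $\Hil$, then $\tr_m(T)=0$ for large $m$.
Such operators are norm dense among all finite rank operators, so $\tr_\infty$ vanishes on the latter.
On the other hand, $\tr_\infty(\Id)=1$.
Thus $\|\Id-T\|_{\mathcal K}\geq1/C$ for every $T$ of finite rank, and $\X$ fails the approximation property.
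By Theorem~\ref{th:pisier}, it is not a weak Hilbert space.
\end{proof}

\begin{proof}[Proof of Theorem~C(b)]
We may assume that $\beta\geq2$.
Let $n:=3\cdot2^m$, and let $d$ be the distance from $Z_m\oplus Z_{m+1}\subset\X$ to $\ell_2^n$.
The matrix $(\langle y',R_my\rangle)_{y,y'\in\Y_m}$ has eigenvalues $\frac12$ and $-1$,
so its determinant is at least $2^{-n}$ in absolute value.
In a Euclidean structure attaining the distance $d$, this matrix is a product of two square matrices,
one made of the vectors $y'$ and the other of the functionals $\langle\cdot,R_my\rangle$.
By Hadamard's inequality and Lemma~\ref{lem:pairs}, the absolute value of the determinant is at most
$(d\,\alpha_m\max_{y\in\Y_m}\|y\|)^n$. Therefore
$$
d\geq c\,(m/\log m)^{\beta+1}\geq c'\log^\beta n.
$$
Since $d_n(\X)$ is non-decreasing and at least one, the bound extends to all $n\geq2$.
\end{proof}

\section{Proof of Theorem~B}

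We may assume that the space is infinite-dimensional.
In Subsections~\ref{ss:short} and~\ref{ss:blocks}, $\X$ is an infinite-dimensional space satisfying
the left inequality in \eqref{eq:H} for $\lambda=3$, with constant $K$.
Constants may depend on $\X$ only.
By Theorem~\ref{th:MP}, $\X$ has cotype $q$ for every $q>2$; we will use $q=3$.

\begin{proposition}\label{prop:bessel}
Let $\X$ be as above, and let $x_1,\dots,x_n\in\X$ satisfy
\begin{equation}\label{eq:bessel}
\|x_i\|\geq\tfrac12\quad(i\in[n]),\qquad\Big\|\sum_{i=1}^na_ix_i\Big\|\leq\|a\|_2\quad(a\in\R^n).
\end{equation}
Then $\Exp\|\sum_i\sigma_ix_i\|\geq c\sqrt n$.
\end{proposition}

Fix such vectors. For a real number $b\in[1,n]$, let $I_b\subset[n]$ contain each index independently with probability $b/n$, and put
$$
\psi(b):=\frac1{\sqrt b}\;\Exp\,\Big\|\sum_{i\in I_b}\sigma_ix_i\Big\|,\qquad
\omega(N):=\sup_{1\leq b\leq\min(N,n)}\frac1{\psi(b)}\quad(N\geq1).
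$$
Averages over signs do not decrease when vectors are added, so $\sqrt b\,\psi(b)$ is non-decreasing.
Also $\psi(1)\leq1$, so $\omega\geq1$. We have to show that $\omega(n)\leq C$.

\subsection{Short random subsequences}\label{ss:short}

\begin{lemma}\label{lem:short}
We have $\omega(N)\leq CN^{1/6}$ for all $N\geq1$.
If $n$ exceeds a universal constant, then also $\omega(\sqrt{\log n})\leq C$.
\end{lemma}
\begin{proof}
Let $b\in[1,n]$ and $k:=\lceil b/2\rceil\leq b$.
Let $\xi_1,\dots,\xi_k$ be a uniform random sequence of distinct elements of $[n]$.
By the Paley--Zygmund inequality, $|I_b|\geq k$ with probability at least $1/8$.
Given its size, the set $I_b$ is uniform. Hence
\begin{equation}\label{eq:subset}
\sqrt b\,\psi(b)\geq\frac18\;\Exp\,\Big\|\sum_{t=1}^k\sigma_tx_{\xi_t}\Big\|.
\end{equation}
By cotype $3$, the right side is at least $cb^{1/3}$. This is the first assertion.

Now let $b\leq\sqrt{\log n}$. Put $\eta:=1/(100k)$ and $\Net:=(\eta\mathbb Z\cap[-1,1])^k$.
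For each $a\in\Net$, choose a norm one functional $f_a$ norming $\sum_ta_tx_{\xi_t}$,
which depends only on the $\xi_t$ with $a_t\neq0$.
By \eqref{eq:bessel}, $\sum_if_a(x_i)^2\leq1$. So, if $a_t=0$, then
$\Prob\{|f_a(x_{\xi_t})|>\eta\}\leq2/(\eta^2n)$.
There are at most $k(201k)^k$ pairs $(a,t)$. For large $n$ it follows that, with probability at least $1/2$,
$$
|f_a(x_{\xi_t})|\leq\eta\qquad\mbox{for all }a\in\Net\mbox{ and all }t\mbox{ with }a_t=0.
$$

Assume that this event holds. Let $\|a\|_\infty=1$ and $T\subset[k]$, and obtain $a'\in\Net$ by rounding $a{\bf 1}_T$ towards zero.
Then $|(a_t-a'_t)f_{a'}(x_{\xi_t})|\leq\eta$ for every $t\in[k]$, and therefore
$$
\Big\|\sum_{t=1}^ka_tx_{\xi_t}\Big\|\geq\Big\|\sum_{t=1}^ka'_tx_{\xi_t}\Big\|-0.01
\geq\Big\|\sum_{t\in T}a_tx_{\xi_t}\Big\|-0.02.
$$
Taking $T=\{t\}$ with $|a_t|=1$, we see that the left side is at least $0.48$.
Thus every coordinate projection has norm at most $1.05$, and $(x_{\xi_t})$ is $3$--unconditional.
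By our assumption on $\X$ and the contraction principle,
$\Exp_\sigma\|\sum_t\sigma_tx_{\xi_t}\|\geq\sqrt k/(2K)$.
Now \eqref{eq:subset} gives $\psi(b)\geq c$.
\end{proof}

\subsection{Random blocks}\label{ss:blocks}

\begin{lemma}\label{lem:blocks}
There is a universal constant $C_0\geq1$ such that, if $k\geq2$ is an integer, $b\geq1$, $kb\leq n$ and
$b\geq C_0\,\omega(kb)^2\log^5k$, then $\psi(kb)\geq\psi(b)/(2K)$.
\end{lemma}
\begin{proof}
Let $\pi(1),\dots,\pi(n)$ be independent variables in $\{0,1,\dots,k\}$, independent of the signs,
each taking every non-zero value with probability $b/n$. Put
$$
z_t:=\frac1{\sqrt b}\sum_{i:\,\pi(i)=t}\sigma_ix_i,\qquad
F(a):=\Big\|\sum_{t=1}^ka_tz_t\Big\|,\qquad\Phi(a):=\Exp F(a).
$$
The function $\Phi$ is invariant under permutations and changes of signs of the coordinates, and
$\Phi({\bf 1}_T)=\sqrt{|T|}\,\psi(|T|b)$ for non-empty $T\subset[k]$.
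If $a^*_r$ is the $r$-th largest of the numbers $|a_t|$, it follows that $\Phi(a)\geq a_r^*\sqrt r/\omega(kb)$.
Hence $\Phi$ is a norm, and
\begin{equation}\label{eq:delta}
\Phi(a)\geq\delta\|a\|_2,\qquad\delta:=\frac1{\omega(kb)\sqrt{1+\log k}}.
\end{equation}
By Lemma~\ref{lem:net}(a), it is enough to find one realization of $(z_t)$ satisfying the hypothesis of that lemma.

\step{Discretization}
Let $P$ be the least integer with $0.95^P\leq1/(20k)$, and let
$V:=\{0\}\cup\{\pm0.95^p:\;0\leq p\leq P\}$. Then $|V|\leq C\log k$.
Given $a$ with $\|a\|_\infty=1$, round its coordinates towards zero to get $a'\in V^k$.
We have $|a_t-a'_t|\leq|a_t|/20+1/(20k)$, so
$$
\Phi(a')\leq\Phi(a),\qquad\Phi(a-a')\leq\tfrac1{20}\Phi(a)+\tfrac1{20}\Phi(e_1)\leq\tfrac1{10}\Phi(a).
$$
By homogeneity and \eqref{eq:delta}, it remains to show that with positive probability
\begin{equation}\label{eq:goal}
|F(a)-\Phi(a)|\leq\tfrac{\delta}{10}\|a\|_2\qquad\mbox{for all }a\in V^k.
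\end{equation}

\step{Exposing the largest coefficients first}
Fix a non-zero $a\in V^k$, and order $[k]$ by decreasing $|a_t|$, breaking ties by the index.
Let $L:=\lceil\log_2(k+1)\rceil$. For $0\leq l\leq L$, let $T_l$ consist of the first $\min(2^l-1,k)$ indices.
Let $\mathcal F_l$ be generated by the sets $\pi^{-1}(t)$, $t\in T_l$, and the signs on these sets, and put
$F_l(a):=\Exp(F(a)\,|\,\mathcal F_l)$. Then $F_0(a)=\Phi(a)$ and $F_L(a)=F(a)$.

Set $a_0:=0$. For $l<L$, write
$$
F(a)=\Big\|\sum_{t\in T_l}a_tz_t+\frac1{\sqrt b}\sum_{i:\,\pi(i)\notin T_l}\sigma_ia_{\pi(i)}\,x_i\Big\|.
$$
Conditionally on $\mathcal F_l$, the coefficients $\sigma_ia_{\pi(i)}$ in the second sum are independent,
and bounded by $a^*_{2^l}\leq2^{-l/2}\|a\|_2$.
By \eqref{eq:bessel}, $F(a)$ is a convex $b^{-1/2}$--Lipschitz function of them.
Theorem~\ref{th:conc}(c) shows that $F(a)-F_l(a)$ is $C(2^lb)^{-1/2}\|a\|_2$--subgaussian.
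By Jensen's inequality, the same holds for $F_{l+1}(a)-F_l(a)$. Thus
\begin{equation}\label{eq:incr}
\Prob\Big\{|F_{l+1}(a)-F_l(a)|>\frac{\delta}{10L}\|a\|_2\Big\}\leq2\exp\big(-c\,2^l\,b\,\delta^2/L^2\big),
\end{equation}
with $c$ universal.

\step{Union bound}
The conditional distribution of the coefficients above does not change when the coordinates of $a$ outside $T_l$ are permuted.
Therefore the event in \eqref{eq:incr} is determined by the set $T_{l+1}$, the restriction of $a$ to this set,
and the number of occurrences of each element of $V$ in $a$.
For a given $l$, the number of distinct events is thus at most
$$
(k|V|)^{2^{l+1}}(k+1)^{|V|}\leq\exp\big(C\,2^l\log^2k\big),
$$
with $C$ universal. If $C_0$ is large, then $c\,b\,\delta^2/L^2\geq C\log^2k+2$.
The union of all the events then has probability at most $\sum_{l\geq0}2\exp(-2^{l+1})<1$.
Outside this union, summation over $l$ gives \eqref{eq:goal}.
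\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bessel}]
Let $N\geq3$ and $b:=C_0\,\omega(N)^2\log^5N$.
Suppose that $b<N'\leq\min(N,n)$, and put $k:=\lfloor N'/b\rfloor$.
Since $N'/2\leq kb\leq N'$, we have $\psi(N')\geq\psi(kb)/\sqrt2$.
This is at least $c\,\psi(b)$, trivially if $k=1$ and by Lemma~\ref{lem:blocks} otherwise. Hence
\begin{equation}\label{eq:rec}
\omega(N)\leq C\,\omega\big(C_0\,\omega(N)^2\log^5N\big),\qquad N\geq3.
\end{equation}
By the first part of Lemma~\ref{lem:short}, the right side is at most $C\omega(N)^{1/3}\log^{5/6}N$.
So $\omega(N)\leq C\log^{5/4}N$, and \eqref{eq:rec} implies
$$
\omega(N)\leq C_1\,\omega\big(C_1\log^8N\big),\qquad N\geq3,
$$
for some $C_1=C_1(\X)\geq3$.
If $n$ is large in terms of $\X$, then $C_1\log^8(C_1\log^8n)\leq\sqrt{\log n}$.
Applying the last inequality twice and then Lemma~\ref{lem:short}, we obtain
$$
\omega(n)\leq C_1^2\,\omega\big(\sqrt{\log n}\big)\leq C.
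$$
For the remaining values of $n$, the bound $\omega(n)\leq Cn^{1/6}$ suffices.
\end{proof}

\subsection{Theorem~B and the Corollary}

\begin{proof}[Proof of Theorem~B]
Assume the left inequality in \eqref{eq:H} for $\lambda=3$, and let $u:\ell_2^N\to\X$ be non-zero.
Choose $k$ maximizing $\sqrt k\,\ap_k(u)$, and put $n:=\lceil k/2\rceil$.
Then $\ap_n(u)\leq2\ap_k(u)$, so some subspace $F$ of codimension less than $n$ satisfies $\|u|_F\|\leq2\ap_k(u)$.
We can choose orthonormal vectors $f_1,\dots,f_n\in F$ successively so that $\|uf_i\|\geq\ap_k(u)$.
Indeed, at each step the available subspace has codimension at most $2n-2<k$.
The vectors $x_i:=uf_i/(2\ap_k(u))$ satisfy \eqref{eq:bessel}, and Proposition~\ref{prop:bessel} gives
$$
\ell(u)\geq\Exp\,\Big\|\sum_{i=1}^ng_i\,uf_i\Big\|\geq\sqrt{\frac2\pi}\;\Exp\,\Big\|\sum_{i=1}^n\sigma_i\,uf_i\Big\|\geq c\sqrt k\,\ap_k(u).
$$
Thus $\X$ has weak cotype $2$.

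The converse is known (see \cite[Chapter~10]{Pisier89}), and we recall the argument.
Let $x_1,\dots,x_k$ be a $\lambda$--unconditional sequence of norm one vectors, and let $ue_t:=x_t$.
Then $\|ua\|\geq\|a\|_\infty/\lambda$.
A subspace of $\ell_2^k$ of dimension at least $k/2$ contains a unit vector $a$ with $\|a\|_\infty\geq1/\sqrt2$,
so $\ap_{\lceil k/2\rceil}(u)\geq1/(2\lambda)$.
Weak cotype $2$ gives $\ell(u)\geq c\sqrt k/\lambda$.
In particular, $\X$ does not contain the spaces $\ell_\infty^k$ uniformly.
By Theorem~\ref{th:MP}, $\ell(u)\leq C\,\Exp\|\sum_t\sigma_tx_t\|\leq C\lambda\|\sum_tx_t\|$, and the result follows.
\end{proof}

\begin{proof}[Proof of the Corollary]
If $\X$ and $\X^*$ have property (H), then both have weak cotype $2$ by Theorem~B.
The right inequality in \eqref{eq:H} prevents $\X$ from containing the spaces $\ell_1^k$ uniformly.
So $\X$ is a weak Hilbert space by Theorem~\ref{th:pisier}, which also gives the converse.
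Consequently, the dual of the space in Theorem~A fails property (H).
\end{proof}

\section{Proof of Theorem~C}

Only part (a) remains. Let $\X$ have property (H); constants may depend on $\X$.
By Theorem~B, $\X$ has weak cotype $2$.
Let $\tau(n)$ be the least number such that
$$
\Exp\,\Big\|\sum_{i=1}^ng_ix_i\Big\|\leq\tau(n)\Big(\sum_{i=1}^n\|x_i\|^2\Big)^{1/2}\qquad\mbox{for all }x_1,\dots,x_n\in\X.
$$
The first lemma is a variant of a reduction due to Figiel, Lindenstrauss and Milman \cite[Lemma~6.1]{FLM77}.

\begin{lemma}\label{lem:cara}
Let $u:\ell_2^N\to\X$ satisfy $\|ue_i\|\leq1$ for all $i$, and let $H\subset\ell_2^N$ have dimension $r$.
Then $\ell(u|_H)\leq\tau(r^2+2)\sqrt N$.
\end{lemma}
\begin{proof}
Put $p_i:=\Proj_He_i$, and let $\gamma$ be a standard Gaussian vector in $H$.
For $h\in H$, choose measurably a functional $\phi_h$ of norm at most one on the range of $u$, with $\phi_h(uh)=\|uh\|$.
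Since $u\gamma=\sum_i\langle\gamma,p_i\rangle ue_i$, we have
$$
\ell(u|_H)=\sum_{i=1}^N\nu_i,\qquad\nu_i:=\Exp\,\langle\gamma,p_i\rangle\,\phi_\gamma(ue_i).
$$
Apply Carath\'eodory's theorem for cones to the vectors $(p_ip_i^\top,\nu_i,1)$.
It gives numbers $c_i\geq0$, at most $r^2+2$ of them non-zero, such that
$$
\sum_ic_i\,p_ip_i^\top=\Proj_H,\qquad\sum_ic_i\nu_i=\ell(u|_H),\qquad\sum_ic_i=N.
$$
The vector $\gamma':=\sum_i\sqrt{c_i}\,g_ip_i$ is standard Gaussian in $H$, and
$\Exp(g_i\,|\,\gamma')=\sqrt{c_i}\,\langle\gamma',p_i\rangle$. Therefore
\[
\ell(u|_H)=\Exp\,\phi_{\gamma'}\Big(\sum_i\sqrt{c_i}\,g_i\,ue_i\Big)\leq\tau(r^2+2)\sqrt N.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:taurec}
For all sufficiently large integers $k$, we have $\tau(k^{10})\leq C\,\tau(k^9)$.
\end{lemma}
\begin{proof}
Let $n:=k^{10}$, and let $x_1,\dots,x_n$ satisfy $\sum_i\|x_i\|^2=n$.
Replace each non-zero $x_i$ by $n_i:=\lceil\|x_i\|^2\rceil$ copies of $x_i/\sqrt{n_i}$.
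This does not change the law of the Gaussian sum, and it produces at most $2n$ vectors.
So it suffices to prove that $\ell(u)\leq C\tau(k^9)\sqrt n$ for every non-zero $u:\ell_2^{2n}\to\X$ with $\|ue_i\|\leq1$.

Let $D:=C_2k^3$, where $C_2=C_2(\X)$ is a large integer.
By weak cotype $2$, there is a subspace $W$ of codimension less than $D$ with $\|u|_W\|\leq C\ell(u)/\sqrt D$.
Split $[2n]$ into $2k$ sets $I_t$ of size $k^9$, and put $W_t:=W\cap\R^{I_t}$.
Let $z_t:=u\,\Proj_{W_t}g$, where $g$ is standard Gaussian in $\R^{2n}$.
These vectors are independent and symmetric, and
$\Exp\|z_t\|\leq\ell(u|_{\R^{I_t}})\leq\tau(k^9)k^{9/2}$.

Let $T$ be the set of those $t$ for which $\Exp\|z_t\|>\ell(u)/(8k)$. For $a\in\R^T$, put
$F(a):=\|\sum_{t\in T}a_tz_t\|$ and $\Phi(a):=\Exp F(a)$.
Then $\Phi(a)\geq\|a\|_\infty\ell(u)/(8k)$, while $F(a)$ is a $C\|a\|_\infty\ell(u)/\sqrt D$--Lipschitz function of $g$.
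By Theorem~\ref{th:conc}(a),
$$
\Prob\big\{|F(a)-\Phi(a)|>\tfrac1{10}\Phi(a)\big\}\leq2\exp(-cD/k^2)=2\exp(-cC_2k).
$$
If $T\neq\emptyset$, the unit sphere of $\Phi$ has a $\frac1{10}$--net of size at most $21^{2k}$.
For $C_2$ large, some realization of $(z_t)_{t\in T}$ therefore satisfies the hypothesis of Lemma~\ref{lem:net}.
Part (b) of that lemma yields
$$
\Exp\,\Big\|\sum_{t\in T}z_t\Big\|\leq C\sqrt k\,\tau(k^9)\,k^{9/2}=C\tau(k^9)\sqrt n,
$$
which also holds if $T=\emptyset$.

The orthogonal complement $H$ of $\bigoplus_tW_t$ has dimension $r\leq2kD=2C_2k^4$.
For large $k$ we have $r^2+2\leq k^9$, so $\ell(u|_H)\leq\tau(k^9)\sqrt{2n}$ by Lemma~\ref{lem:cara}.
Altogether,
$$
\ell(u)\leq\ell(u|_H)+\Exp\,\Big\|\sum_{t\in T}z_t\Big\|+\sum_{t\notin T}\Exp\|z_t\|
\leq C\tau(k^9)\sqrt n+\tfrac14\ell(u),
$$
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~C(a)]
Lemma~\ref{lem:taurec} with $k=\lceil n^{1/10}\rceil$ gives $\tau(n)\leq C\tau(\lfloor n^{19/20}\rfloor)$ for large $n$.
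After $O(\log\log n)$ iterations we get $\tau(n)\leq C\log^{\beta_0}n$ for some $\beta_0=\beta_0(\X)$ and all $n\geq2$.

Let $E\subset\X$ have dimension $n\geq2$. Let $x_1,\dots,x_N\in E$, and define $u$ by $ue_i:=x_i$.
The law of $\sum_ig_ix_i$ depends only on $\sum_ix_i\otimes x_i$.
Carath\'eodory's theorem, applied to the vectors $(x_i\otimes x_i,\|x_i\|^2)$, thus gives
$$
\ell(u)\leq\tau(n^2+1)\Big(\sum_i\|x_i\|^2\Big)^{1/2}.
$$
For the reverse estimate we use the standard dyadic argument (cf.\ \cite{MiP86}).
By weak cotype $2$, for each $l\geq0$ there is an operator $u_l$ of rank less than $2^l$ with $\|u-u_l\|\leq C2^{-l/2}\ell(u)$.
Here $u_0=0$, and we take $u_l=u$ once $2^l$ exceeds the rank of $u$.
The $2$--summing norm of an operator $v$ of rank $r$ is at most $\sqrt r\,\|v\|$ (see \cite{TJ89}),
so $(\sum_i\|(u_{l+1}-u_l)e_i\|^2)^{1/2}\leq C\ell(u)$. Summing over $l$, we obtain
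$$
\Big(\sum_i\|x_i\|^2\Big)^{1/2}\leq C\log n\;\ell(u).
$$
By Theorem~\ref{th:kwapien}, $d_{BM}(E,\ell_2^n)\leq C\log^{\beta_0+1}n$.
\end{proof}

\end{document}
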